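\documentclass{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bC{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\fp{{\mathfrak p}}
\def\fd{{\mathfrak d}}
\def\SL{{\rm SL}}

\begin{document}

\title{The least ordinary prime of a newform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Linnik's theorem for ordinary primes: every newform of
weight $k\geq 3$ and level $N$ is ordinary at some place above a prime
$p\nmid N$ with $k<p\ll_{\eta}(Nk^2)^{1+\eta}$, for any $\eta>0$. The bound is
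effective, unconditional, and independent of the Hecke field. It comes from a
lower bound for the size of a cusp form whose $n$-th Fourier coefficient is
divisible by $n$ for all $n\leq x$. We show that this lower bound is optimal in
$x$, $k$ and $N$ at once, up to logarithmic factors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main concepts and results}
In a recent article \cite{wyz}, Wang, Yi and Zhang proved that Ramanujan's form
$\Delta$ is ordinary at more than $1/500$ of the primes. The present work deals
with a question that only appears when the form is allowed to vary: how large
can the {\it first} ordinary prime of a newform be, in terms of its weight and
level?

We begin with some background. Let $f=\sum a_nq^n$ be a newform of weight $k$,
level $N$ and arbitrary character, and let $K_f$ be its Hecke field. We write
$\omega_f(p)$ for the proportion of the embeddings
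$K_f\rightarrow\overline{\bQ}_p$ that send $a_p$ to a unit, and we call $p$
{\it ordinary} for $f$ if $\omega_f(p)>0$. These are the primes at which Hida's
theory \cite{hida} applies to $f$.

In weights $2$ and $3$, Deligne's bound shows that $a_p/p$ is bounded, and this
is the usual source of ordinary primes; cf.\ \cite{gee}, Lemma 3.2. That
argument stops at weight $4$. One expects almost all primes to be ordinary for a
form without complex multiplication \cite{gouvea}, but even their infinitude is
recorded as open in \cite{bcgnt}, \S 1.1, and \cite{wyz} treats the one form
$\Delta$. In the other direction, any finite set of primes is non-ordinary for
some newform of level one \cite{jmo}. So the least ordinary prime is unbounded
as $f$ varies. We know of no upper bound for it in the literature that applies
to general newforms of weight $k\geq 4$.

Set
$$
\mu(N)=N\prod_{p|N}\left(1+\frac1p\right),\qquad L=\log (2Nk)\,.
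$$
Our main result is that every newform of weight $k\geq 3$ has an ordinary prime
$p\nmid N$ in the range
\begin{equation}\label{linnik}
k<p\leq C\mu(N)k^2L^4\,,
\end{equation}
where $C$ is an effective absolute constant. Up to logarithms, the right hand
side is the analytic conductor $Nk^2$. We also count the ordinary primes up to
any $x$ beyond this threshold, uniformly in $f$; cf.\ Theorem \ref{main}.

The eigenform property enters only through the following fact. At a
non-ordinary prime that does not ramify in $K_f$, the Euler factor of $f$ forces
the primitive $\sum a_nq^n/n$ to be integral. Forms with an integral primitive
are called {\it magnetic} \cite{pz}, and we measure how far an arbitrary cusp
form is from being magnetic. Suppose, for simplicity, that $N$ is odd, and that
$f\neq 0$ is a cusp form with integer coefficients $|a_n|\leq Hn^k$ such that
$n$ divides $a_n$ for all $n\leq x$. Here $H\geq 1$. If $x$ exceeds the bound in
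(\ref{linnik}), we show that
\begin{equation}\label{height}
\log H\gg\frac{x}{\mu(N)kL^2}\,.
\end{equation}
For even $k\geq 16$, the box principle produces such forms with
$\log H\ll x\log x/(\mu(N)k)$. Thus (\ref{height}) is sharp up to a factor
$L^2\log x$; cf.\ Theorem \ref{magnetic} and Proposition \ref{sharp}.

The plan of the proof is that of \cite{wyz}, which in turn builds on an
observation of Calegari, Dimitrov and Tang \cite{cdt}, \S 15.5. From \cite{wyz}
we take the passage to the denominators of $a_n/n$ for odd $n$, the comparison of
the $2$-adic and complex sizes of a determinant of Fourier coefficients (an
interpolation determinant in the sense of Laurent \cite{laurent}), and the idea
that the primitive is $2$-adically a polynomial of degree $k-2$ in one
quasimodular variable. In \cite{wyz}, this last property is obtained from theta
identities special to $\Delta$, and the determinant is shown to be non-zero by
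Shidlovsky's lemma, with an unspecified constant.

Three further ingredients give uniformity in $N$ and $k$. The first is a Neumann
series that yields the $2$-adic expansion in any level and weight, at a rate that
depends on neither (Lemma \ref{neumann}). It is an explicit instance of the
overconvergence of primitives studied by Coleman \cite{coleman}. The second is
an explicit zero estimate that is linear in $\mu(N)$ (Proposition \ref{zero}).
It adapts the Wronskian argument used by Mason \cite{mason} and Pellarin
\cite{pellarin}. The third is a bound for the root discriminant of $K_f$ (in
Lemma \ref{euler}). We need it because $K_f$ might ramify at every prime in the
range (\ref{linnik}).

\subsection{Classical analogues}
For the multiplicative group, the counterpart of our primitive is the logarithm
$\sum q^n/n$. The common denominator of its first $x$ coefficients is
${\rm lcm}(1,\ldots,x)$, and an exponential lower bound for this number is
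Chebyshev's lower bound for the number of primes. For a newform of weight $2$
with integer coefficients, $\sum a_nq^n/n$ is the logarithm of a formal group
over $\bZ$ \cite{honda}, and the good ordinary primes are those at which this
group has height one. Our estimates may therefore be read as Chebyshev bounds for
the Euler product of $f$. They hold as soon as $x$ exceeds a fixed power of the
conductor, as does Linnik's theorem on primes in progressions \cite{linnik}. No
information on zeros of $L$-functions is used.

\subsection{Notation}
We put $q=\exp(2\pi i\tau)$ and $\theta=q\,d/dq$. The symbols $E_2$, $E_4$,
$\Delta$, $j$ have their usual meaning, the Eisenstein series having constant
term $1$. Throughout, $k\geq 2$, and $\varepsilon$ is a character mod $N$ with
$\varepsilon(-1)=(-1)^k$. We set
$$
\begin{array}{ccl}
m&=&k-2\,,\\
\Gamma&=&\Gamma_0(4N)\,,\\
\mu&=&[\SL_2(\bZ):\Gamma]=\mu(4N)\,.
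\end{array}
$$
Then $\mu\geq 6$ and $\mu(N)\leq\mu\leq 6\mu(N)\leq 6N^2$. The constants $C_i$,
and those implied by $O$, $\ll$ and $\asymp$, are positive, absolute and
effectively computable. We refer to \cite{miyake} for the theory of newforms.

\subsection{Structure of the paper}
Primitives of cusp forms are introduced in \S 2, where we study their
denominators, their $2$-adic expansions, and the vanishing of polynomials in
them. The bounds (\ref{height}) and (\ref{linnik}) are proved in \S 3, together
with the optimality of the first. In \S 4 we discuss what the method leaves
open.

\section{Main concepts}

\subsection{Primitives and their denominators}

\begin{definition}
Let $H\geq 1$. A cusp form $\sum a_nq^n$ of weight $\kappa$ is
{\it $H$-bounded} if its coefficients are integers of a number field $K$, and
$|\iota(a_n)|\leq Hn^{\kappa}$ for all $n$ and all embeddings
$\iota:K\rightarrow\bC$.
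\end{definition}

\begin{example}\label{deligne}
If $G$ is a newform of weight at least $2$ and $t\geq 1$ is an integer, then
$G(t\tau)$ is $1$-bounded. This follows from Deligne's bound \cite{deligne},
applied to all the conjugates of $G$.
\end{example}

\begin{definition}\label{prim}
Let $f=\sum a_nq^n\in S_k(\Gamma_0(N),\varepsilon)$ have coefficients in the ring
of integers $\cO_K$ of a number field. Its {\it odd part} and its {\it odd
primitive} are
$$
F=\sum_{n\ {\rm odd}}a_nq^n\in S_k(\Gamma,\varepsilon)\,,\qquad
g=\sum_{n\ {\rm odd}}\frac{a_n}{n}q^n\,.
$$
Let $\fd(x)\subset\cO_K$ be the inverse of the fractional ideal generated by $1$
and the numbers $a_n/n$ with $n\leq x$ odd. The {\it denominator function} of $f$
is
$$
\delta_f(x)=\frac{\log{\rm Norm}\,\fd(x)}{[K:\bQ]}\,.
$$
\end{definition}

The ideal $\fd(x)$ is prime to $2$. The function $\delta_f$ is non-decreasing,
and it does not change if $K$ is enlarged.

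\begin{lemma}\label{euler}
If $f$ is a newform of weight $k\geq 3$ and level $N$, then for $x\geq 2$,
$$
\delta_f(x)\leq\Bigl(18kL+\sum_{p\leq x}\omega_f(p)\Bigr)\log x\,.
$$
\end{lemma}

{\it Proof}. Take $K=K_f$, and let $n_K=[K:\bQ]$. For a prime $\fp$ of $K$ above
$p$, let $e_{\fp}$ and $f_{\fp}$ be its ramification index and residue degree.
If $e_{\fp}=1$ and $a_p\in\fp$, then $p$ divides $a_p$ locally at $\fp$. Since
$k\geq 3$, the relation
$$
a_{p^{i+1}}=a_pa_{p^i}-\varepsilon(p)p^{k-1}a_{p^{i-1}}
$$
then shows that $p^i$ divides $a_{p^i}$ locally at $\fp$, for all $i$. By
multiplicativity, $\fp\nmid\fd(x)$. Any other $\fp$ occurs in $\fd(x)$ with
exponent at most $e_{\fp}\lfloor\log x/\log p\rfloor$. Hence
\begin{equation}\label{split}
\delta_f(x)\leq\Bigl(\frac1{n_K}\sum_{e_{\fp}>1}e_{\fp}f_{\fp}
+\sum_{p\leq x}\omega_f(p)\Bigr)\log x\,.
\end{equation}

The $a_n$ with $n\leq kN^2$ span $K$ over $\bQ$. Otherwise, some $\alpha\neq 0$
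in $K$ has ${\rm Tr}(\alpha a_n)=0$ for all these $n$. The form
$\sum_{\iota}\iota(\alpha)f^{\iota}\in S_k(\Gamma_1(N))$ is then zero by the
valence formula, although the conjugate newforms $f^{\iota}$ are linearly
independent. In particular $n_K\leq kN^2$. Choose a basis of $K$ among these
$a_n$. Hadamard's inequality and Example \ref{deligne} give
$$
\frac{\log|{\rm disc}\,K|}{n_K}\leq\log n_K+2k\log(kN^2)\leq 6kL\,.
$$
The different of $K$ is divisible by $\fp^{e_{\fp}-1}$, and
$e_{\fp}\leq 2(e_{\fp}-1)$ when $e_{\fp}>1$. So the first term inside the
parentheses in (\ref{split}) is at most $12kL/\log 2\leq 18kL$. \qed

\subsection{Modular and quasimodular multipliers}
The group $\Gamma$ has no elliptic points. A non-zero form in
$M_{\kappa}(\Gamma,\chi)$ has at most $\kappa\mu/12$ inequivalent zeros, so this
space has dimension at most $\kappa\mu/12+1$.

\begin{lemma}\label{mult}
Let $\kappa\geq 14$, and let $\chi$ be a character mod $4N$ with
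$\chi(-1)=(-1)^{\kappa}$. Then $S_{\kappa}(\Gamma,\chi)$ contains
$\lceil\mu/4\rceil$ forms that are $1$-bounded and linearly independent over
$\bC(j)$.
\end{lemma}

{\it Proof}. Write $S=S_{\kappa}(\Gamma,\chi)$. As $\Gamma$ has at most $\mu$
cusps, the dimension formula \cite{co} gives
$$
\dim S\geq\frac{(\kappa-1)\mu}{12}-\frac{\mu}{2}\geq\frac{\kappa\mu}{24}\,.
$$
The space $S$ is spanned by forms as in Example \ref{deligne}. Among them, choose
a maximal family $\Phi_1,\ldots,\Phi_{\rho}$ that is independent over $\bC(j)$.
Each $\Phi\in S$ is uniquely $\sum R_i(j)\Phi_i$, where the rational functions
$R_i$ depend linearly on $\Phi$. Fix $\lfloor\kappa/12\rfloor+1$ complex numbers,
different from $0$ and $1728$, at which the $R_i$ are regular for all $\Phi$. If
all the $R_i$ vanish at all these numbers, then $\Phi$ has more than
$\kappa\mu/12$ inequivalent zeros, so $\Phi=0$. Therefore
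$\dim S\leq\rho(\kappa/12+1)\leq\rho\kappa/6$, and $\rho\geq\mu/4$. \qed

\begin{definition}
For integers $w,\sigma\geq 0$, the space of {\it quasimodular forms} of weight
$w$, depth at most $\sigma$ and character $\chi$ is
$$
\cQ_w^{\sigma}(\chi)=\sum_{b=0}^{\sigma}M_{w-2b}(\Gamma,\chi)E_2^b\,.
$$
\end{definition}

Weights and depths add under multiplication, and
\begin{equation}\label{dimQ}
\dim\cQ_w^{\sigma}(\chi)\leq(\sigma+1)\left(\frac{w\mu}{12}+1\right).
\end{equation}

\subsection{The $2$-adic expansion of a primitive}
Let $f$, $F$, $g$, $K$ be as in Definition \ref{prim}, and let $\cO_{(2)}$ be the
ring obtained from $\cO_K$ by inverting the odd integers. We use the form
$$
h=2E_2(4\tau)-E_2(2\tau)\in M_2(\Gamma_0(4))\,,
$$
whose expansion lies in $1+24q^2\bZ[[q^2]]$. Define power series $T_i$ by
$$
T_0=h^{-1}F\,,\qquad T_{i+1}=T_i-h^{-1}\theta T_i\,.
$$

\begin{lemma}\label{neumann}
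For all $i\geq 0$ and $t\geq 1$, the following hold.
\begin{enumerate}
\item $T_i\in 2^iq\,\cO_K[[q^2]]$.
\item $g\equiv T_0+\cdots+T_{t-1}$ mod $2^t\cO_{(2)}[[q]]$.
\item $h^{2i+1}T_i\in\cQ^m_{m+4i+2}(\varepsilon)$.
\end{enumerate}
\end{lemma}

{\it Proof}. We have $T_{i+1}=h^{-1}(h-\theta)T_i$. Both $h-1$ and $\theta-1$
send $q\,\cO_K[[q^2]]$ into $2q\,\cO_K[[q^2]]$, and (1) follows by induction.

Summing the identities $\theta T_i=h(T_i-T_{i+1})$, we find
$$
\theta(g-T_0-\cdots-T_{t-1})=hT_t\,.
$$
Since $\theta$ is an automorphism of $q\,\cO_{(2)}[[q^2]]$, assertion (2) follows
from (1).

For (3), let $\partial=\theta-\kappa E_2/12$ be the Serre derivative in weight
$\kappa$. It is a derivation, it raises weights by $2$, and it preserves
holomorphic modular forms. If $\varphi$ is a meromorphic modular form of weight
$m-2b$, then Ramanujan's identity $12\,\theta E_2=E_2^2-E_4$ gives
\begin{equation}\label{raise}
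\theta(\varphi E_2^b)=\frac{m-b}{12}\varphi E_2^{b+1}+(\partial\varphi)E_2^b
-\frac{b}{12}E_4\varphi E_2^{b-1}\,.
\end{equation}
Assume that $T_i=\sum_{b\leq m}\varphi_bE_2^b$, where $\varphi_b$ has weight
$m-2b$ and character $\varepsilon$, and $h^{2i+1}\varphi_b$ is a holomorphic
modular form. This is true for $i=0$. Then $h^{2i+2}\partial\varphi_b$ is a
holomorphic modular form, and the first term on the right of (\ref{raise})
vanishes for $b=m$. So $T_{i+1}$ has an expression of the same kind, with
$h^{2i+3}$ in place of $h^{2i+1}$. \qed

\medskip

The point of (3) is that the depth does not grow with $i$.

\subsection{A zero estimate}
We keep the notation above, and assume that $F\neq 0$. For a row vector
$v=(c,d)\in\bC^2$ and $\gamma\in\Gamma$, we set
$$
I(v;\tau)=2\pi i\int_{i\infty}^{\tau}F(\zeta)(c\zeta+d)^m\,d\zeta\,,\qquad
\xi_{\gamma}(v)=2\pi i\int_{\gamma^{-1}(i\infty)}^{i\infty}
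F(\zeta)(c\zeta+d)^m\,d\zeta\,.
$$
Both are homogeneous polynomials of degree $m$ in $v$, and
$g(\tau)=I((0,1);\tau)$. If $\gamma$ has bottom row $(c_{\gamma},d_{\gamma})$, a
change of variables shows that
\begin{equation}\label{transf}
I(v;\gamma\tau)=\varepsilon(d_{\gamma})
\bigl(I(v\gamma;\tau)+\xi_{\gamma}(v\gamma)\bigr)\,.
\end{equation}
We put $z_{\gamma}=\xi_{\gamma}(c_{\gamma},d_{\gamma})$.

\begin{lemma}\label{dense}
The points $(c_{\gamma},d_{\gamma},z_{\gamma})$, for $\gamma\in\Gamma_1(4N)$, are
Zariski dense in $\bC^3$.
\end{lemma}

{\it Proof}. Let $V_m$ be the space of homogeneous polynomials of degree $m$ on
$\bC^2$. The maps $(v,z)\mapsto(vA,z+\xi(vA))$, with $A\in\SL_2(\bC)$ and
$\xi\in V_m$, form an algebraic group $\SL_2\ltimes V_m$. By (\ref{transf}), the
rule $\gamma\mapsto(\gamma,\xi_{\gamma})$ is a homomorphism from $\Gamma_1(4N)$
to this group, acting on the right. The points in the statement form the orbit
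of $((0,1),0)$.

Let $G$ be the Zariski closure of the image. It surjects onto $\SL_2$, so
$G\cap V_m$ is a subrepresentation of the irreducible representation $V_m$. If
this intersection is zero, then $G$ is a Levi subgroup, hence a conjugate of
$\SL_2$ by an element of $V_m$. The period cocycle $\xi$ of $F$ is then a
coboundary. This contradicts the Eichler--Shimura theorem, by which the period
map $S_k(\Gamma_1(4N))\rightarrow H^1(\Gamma_1(4N),V_m)$ is injective
(\cite{shimura}, \S 8.2). So $G$ is the whole group, which is transitive on the
set $v\neq 0$. \qed

\begin{proposition}\label{zero}
Let $u\geq 1$ and $w\geq\sigma\geq 0$ be integers. Consider a sum
$$
P=\sum_{a,b}\Phi_{ab}E_2^bg^a\,,\qquad
\Phi_{ab}\in M_{w-2b-am}(\Gamma,\varepsilon^{-a})\,,
$$
over the pairs with $0\leq a<u$, $b\geq 0$ and $b+am\leq\sigma$. If the
$\Phi_{ab}$ are not all zero, then $P\neq 0$, and
$$
{\rm ord}_{q=0}P\leq\frac{\mu r(w+r)}{12}\,,\qquad
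\text{where }r=u(\sigma+1)\,.
$$
\end{proposition}

{\it Proof}. For fixed $\tau$, the polynomials
$$
X_1=c\tau+d\,,\qquad X_2=(c\tau+d)E_2(\tau)+\frac{6c}{\pi i}\,,\qquad
X_3=z+I((c,d);\tau)
$$
form a system of coordinates on the space $\bC^3$ of triples $(c,d,z)$. Set
$$
Q(c,d,z;\tau)=\sum_{a,b}\Phi_{ab}(\tau)X_1^{\sigma-b-am}X_2^bX_3^a\,.
$$
At the point $(c_{\gamma},d_{\gamma},z_{\gamma})$ we have
$E_2(\gamma\tau)=X_1X_2$, and $g(\gamma\tau)=\varepsilon(d_{\gamma})X_3$ by
(\ref{transf}). It follows that
\begin{equation}\label{slash}
(P|_{w-\sigma}\gamma)(\tau)=Q(c_{\gamma},d_{\gamma},z_{\gamma};\tau)\,,\qquad
\gamma\in\Gamma\,.
\end{equation}
If $P=0$, then $Q$ vanishes identically by Lemma \ref{dense}, and so do all the
$\Phi_{ab}$. Thus $P\neq 0$.

The polynomial $Q$ has degree less than $u$ in $z$, and the coefficient of $z^a$
is homogeneous of degree $\sigma-am$ in $(c,d)$. So at most $r$ monomials occur
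in $Q$. By (\ref{slash}), the functions $P|_{w-\sigma}\gamma$ span a space of
dimension $\rho\leq r$. Let $P_1=P,P_2,\ldots,P_{\rho}$ be a basis, and let
$W\neq 0$ be its Wronskian with respect to $\tau$. By the chain rule, $\Gamma$
acts on $W$ through a character in weight
$$
\lambda=\rho(w-\sigma+\rho-1)\leq r(w+r)\,.
$$
Let $\Pi$ be the product of the $\mu$ functions $W|_{\lambda}\gamma$, where
$\gamma$ runs through representatives of $\Gamma\backslash\SL_2(\bZ)$ that
include the identity. Then $\SL_2(\bZ)$ acts on $\Pi$ through a character in
weight $\mu\lambda$. Its characters have order dividing $12$, so $\Pi^{12}$ is
invariant in weight $12\mu\lambda$.

Call a holomorphic function on the upper half plane {\it moderate} if it is
bounded by a constant times a power of $(1+|\tau|^2)/{\rm Im}\,\tau$. Moderate
functions form a ring that is stable under differentiation and under the slash
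actions of $\SL_2(\bZ)$. This ring contains $P$, whose coefficients grow
polynomially. So it contains the $P_i$, their derivatives, and all the factors
of $\Pi$. In particular, $\Pi^{12}$ is a non-zero holomorphic modular form of
level one.

Let $n={\rm ord}_{q=0}P$. As ${\rm Im}\,\tau\rightarrow\infty$ in a vertical
strip, each derivative of $P$ is at most a constant times $|q|^n$. Hence $W$ and
$\Pi$ are at most $|q|^n$ times a power of ${\rm Im}\,\tau$. So $\Pi^{12}$
vanishes to order at least $12n$ at the cusp, and the valence formula gives
$12n\leq\mu\lambda$. \qed

\section{Main results}

We first bound the denominator function of an arbitrary cusp form from below. We
then specialize to newforms, and finally test the bound against examples.

\subsection{Cusp forms}

\begin{theorem}\label{magnetic}
There are constants $C_1$, $C_2$ with the following property. Let $k\geq 2$, and
let $f\in S_k(\Gamma_0(N),\varepsilon)$ be an $H$-bounded form with non-zero odd
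part. Then
$$
\delta_f(x)+\log H\geq\frac{x}{C_2\,\mu(N)kL^2}\qquad
\text{for all }x\geq C_1\mu(N)k^2L^4\,.
$$
\end{theorem}

When $N$ is odd, every non-zero $f$ has non-zero odd part (\cite{miyake}, Theorem
4.6.8). We therefore obtain (\ref{height}):

\begin{corollary}\label{magcor}
Let $N$ be odd, let $x\geq C_1\mu(N)k^2L^4$, and let
$f\in S_k(\Gamma_0(N),\varepsilon)$ be non-zero and $H$-bounded. If $n$ divides
$a_n$ for all odd $n\leq x$, then $\log H\geq x/(C_2\,\mu(N)kL^2)$.
\end{corollary}

{\it Proof of Theorem \ref{magnetic}}. Let $u\geq 144$ be a multiple of $16$, let
$s=uk$, and let $D\geq us$ be an integer. We shall choose $u$ and $D$ at the end.
Put
$$
w=20s+12D\,,\qquad Y=9\mu usD\,,\qquad t=\frac{uD}{16}\,.
$$
For $0\leq a<u$ and $0\leq b<s$, the integer $\kappa_{ab}=20s-2b-am$ lies between
$17s$ and $20s$, and has the parity of $ak$. Lemma \ref{mult} provides
$1$-bounded forms
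$$
\Phi_{abi}\in S_{\kappa_{ab}}(\Gamma,\varepsilon^{-a})\,,\qquad
1\leq i\leq\lceil\mu/4\rceil\,,
$$
that are independent over $\bC(j)$ for each $(a,b)$. We enlarge $K$ so that it
contains their coefficients, and consider the series
\begin{equation}\label{columns}
\Psi_{abil}=\Delta^{l}E_4^{3(D-l)}\Phi_{abi}E_2^bg^a\in\cO_{(2)}[[q]]\,,\qquad
0\leq l\leq D\,.
\end{equation}
Their number $J=us\lceil\mu/4\rceil(D+1)$ is even, and
\begin{equation}\label{J}
\frac{\mu usD}{4}\leq J\leq Y\,.
\end{equation}

\medskip
\noindent{\it Claim 1. The matrix whose columns list the coefficients of $q^n$,
$0\leq n\leq Y$, in the series (\ref{columns}) has rank $J$.}
\medskip

We have $\Delta^lE_4^{3(D-l)}=\Delta^Dj^{D-l}$. So a non-trivial linear
combination of the series (\ref{columns}) is a sum $P$ as in Proposition
\ref{zero}, with $\sigma=2s$ and with coefficients $\Phi_{ab}$ that are not all
zero. Here $r\leq 3us\leq 3D$ and $w\leq 32D$. Therefore $P$ vanishes to order at
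most $\mu\cdot 3us\cdot 35D/12\leq Y$, which proves the claim.

\medskip

We fix a non-singular $J\times J$ submatrix $A$ of this matrix.

\medskip
\noindent{\it Claim 2. We have $\fd(Y)^{uJ}\det A\subset 2^{tJ/2}\cO_K$.}
\medskip

Multiplication by $\fd(Y)^u$ makes every entry of $A$ integral. This proves the
inclusion locally at the primes not above $2$. It remains to show that
$\det A\in 2^{tJ/2}\cO_{(2)}$.

By parts (1) and (2) of Lemma \ref{neumann},
$$
g^a\equiv\sum_{i_1+\cdots+i_a<t}T_{i_1}\cdots T_{i_a}\quad
{\rm mod}\ 2^t\cO_{(2)}[[q]]\,.
$$
Replace $g^a$ by this sum in (\ref{columns}), and call the result
$\Psi'_{abil}$. In each term we have $\sum_{\nu}(2i_{\nu}+1)\leq 2t+u$. So part
(3) of the lemma shows that
$$
h^{2t+u}\Psi'_{abil}\in\cQ^{2s}_{w+4t+2u}(1)\,,
$$
a space that does not depend on $a,b,i,l$. Now $w+2u\leq 34D$, $\mu\geq 6$ and
$9D\leq t$. By (\ref{dimQ}) and (\ref{J}), the series $\Psi'_{abil}$ span a space
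of dimension at most
$$
3s\cdot\frac{(36D+4t)\mu}{12}=\mu s(9D+t)\leq\frac{\mu usD}{8}\leq\frac J2\,.
$$
Thus $A=A'+2^tA''$, where $A'$ and $A''$ have entries in $\cO_{(2)}$, and $A'$
has rank at most $J/2$. Expand $\det A$ multilinearly in the columns. A non-zero
term takes at least $J/2$ columns from $2^tA''$, and the claim follows.

\medskip
\noindent{\it Claim 3. For every embedding $\iota:K\rightarrow\bC$,}
$$
\frac1J\log|\iota(\det A)|\leq u\log H+C_3D\log(9\mu us)\,.
$$

Let $y=D/Y=1/(9\mu us)$, and consider the submultiplicative norm
$$
\Bigl\|\sum b_nq^n\Bigr\|=\sum|\iota(b_n)|\exp(-ny)\,.
$$
For $\kappa\geq 1$ we have $n^{\kappa}\leq(2\kappa/y)^{\kappa}\exp(ny/2)$, whence
$$
\sum_{n\geq 1}n^{\kappa}\exp(-ny)\leq(2\kappa/y)^{\kappa+1}\,.
$$
Since $40s\leq 1/y$, this gives
$$
\|\Phi_{abi}\|\leq y^{-2(20s+1)}\,,\qquad\|g\|\leq Hy^{-2(k+1)}\,,
$$
and it bounds each of $\|\Delta\|$, $\|E_4\|$, $\|E_2\|$ by $y^{-O(1)}$. As
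$uk=s\leq D$, we obtain
$$
\log\|\Psi_{abil}\|\leq u\log H+O(D\log(1/y))\,.
$$
For $n\leq Y$, the coefficient of $q^n$ in $\iota(\Psi_{abil})$ has absolute value
at most $\exp(D)\|\Psi_{abil}\|$. The claim now follows from Hadamard's
inequality, because $\log J\leq\log(D/y)$.

\medskip

We take norms in Claim 2, use Claim 3, and divide by $uJ[K:\bQ]$. Since
$\det A\neq 0$, the result is
\begin{equation}\label{final}
\frac{D\log 2}{32}\leq\delta_f(Y)+\log H+C_3D\,\frac{\log(9\mu ku^2)}{u}\,.
\end{equation}
We have $\log(\mu k)\ll L$. So we may take $u=16\lceil C_4L\rceil$, with
$C_4\geq 9$ so large that the last term of (\ref{final}) is at most
$D\log 2/64$. Then $us=u^2k\asymp kL^2$. Given $x\geq 9\mu(us)^2$, we choose
$D=\lfloor x/(9\mu us)\rfloor$. This satisfies $D\geq us$ and $Y\leq x$, so
$$
\delta_f(x)+\log H\geq\frac{D\log 2}{64}\gg\frac{x}{\mu(N)kL^2}\,.
$$
Finally, $9\mu(us)^2\ll\mu(N)k^2L^4$. \qed

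\subsection{Newforms}

\begin{theorem}\label{main}
There are constants $C_5$, $C_6$ with the following property. Let $f$ be a newform
of weight $k\geq 3$, level $N$ and any character. Then
$$
\sum_{\substack{k<p\leq x\\ p\nmid N}}\omega_f(p)\geq
\frac{1}{C_6\,\mu(N)kL^2}\cdot\frac{x}{\log x}\qquad
\text{for all }x\geq C_5\mu(N)k^2L^4\,.
$$
\end{theorem}

\begin{corollary}\label{least}
Every newform $f$ of weight $k\geq 3$ and level $N$ has an ordinary prime
$p\nmid N$ with $k<p\leq C_5\mu(N)k^2L^4$. In particular,
$p\ll_{\eta}(Nk^2)^{1+\eta}$ for every $\eta>0$.
\end{corollary}

{\it Proof of Theorem \ref{main}}. The form $f$ is $1$-bounded, and its odd part
is non-zero because $a_1=1$. At most $k+2L\leq 2kL$ primes satisfy $p\leq k$ or
$p|N$. If $C_5\geq C_1$, Theorem \ref{magnetic} and Lemma \ref{euler} give
$$
\sum_{\substack{k<p\leq x\\ p\nmid N}}\omega_f(p)\geq
\frac{x}{C_2\,\mu(N)kL^2\log x}-20kL\,.
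$$
We may assume $C_5\geq 1$. The function $x/\log x$ is increasing in our range,
and $\log(\mu(N)k^2L^4)\leq 6L$. Hence
$$
\frac{x}{\log x}\geq\frac{C_5}{6+\log C_5}\,\mu(N)k^2L^3\,.
$$
For $C_5$ large enough, the main term above is therefore at least $40kL$, and the
theorem holds with $C_6=2C_2$. \qed

\subsection{Optimality}

\begin{proposition}\label{sharp}
Let $k\geq 16$ be even, and let $x\geq 2$. There is a non-zero $H$-bounded form
$\sum a_nq^n\in S_k(\Gamma_0(N))\cap\bZ[[q]]$ such that $n$ divides $a_n$ for all
$n\leq x$, with
$$
\log H\ll\frac{x\log x}{\mu(N)k}+kL\,.
$$
\end{proposition}

In the range of Corollary \ref{magcor}, the first term dominates. So the bound in
that corollary cannot be improved by more than a factor $O(L^2\log x)$.

\medskip

{\it Proof}. For $tN'|N$ and $1\leq l\leq kN^2$, consider
$\sum_Ga_l(G)G(t\tau)$, where $G$ runs through the newforms in
$S_k(\Gamma_0(N'))$. These sums have coefficients in $\bZ$. By the valence
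formula, the vectors $(a_l(G))_l$ are linearly independent for each $N'$. So each
sum has at most $kN^2$ terms and is $(kN^2)^{k+1}$-bounded, and together the sums
span $S_k(\Gamma_0(N))$. Choose a basis among them.

The numbers of cusps, and of elliptic points of either order, are at most
$\mu(N)$. By the dimension formula, the basis has
$$
\rho\geq\frac{(k-14)\mu(N)}{12}\geq\frac{k\mu(N)}{96}
$$
elements. Let $B$ be the integer part of $(\lfloor x\rfloor!)^{1/\rho}$. There are
more than $\lfloor x\rfloor!$ combinations of the basis with coefficients in
$\{0,\ldots,B\}$. So two of them have $n$-th coefficients congruent mod $n$ for
every $n\leq x$. Their difference has the required properties, with
$H=\rho B(kN^2)^{k+1}$. \qed

\section{Final Remarks and Questions}

\begin{remark}
Theorem \ref{magnetic} includes the weight $2$, but Lemma \ref{euler} does not:
there, a non-ordinary $p$ can divide the denominator of $a_{p^2}/p^2$. Only the
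primes $p\leq\sqrt x$ are affected, and they add $O(\sqrt x)$ to $\delta_f(x)$.
So the inequality of Theorem \ref{main} holds for $k=2$ once $x$ exceeds a
constant times $\mu(N)^2L^4$.
\end{remark}

\begin{remark}
We do not claim that Corollary \ref{least} is optimal. If $a_p$ behaves randomly
mod $p$, as in \cite{gouvea}, the least ordinary prime should be at most a power
of $L$. However, Proposition \ref{sharp} with $x=\mu(N)k^2$ gives cusp forms that
are magnetic up to $x$, and whose coefficients up to $x$ have size
$\exp(O(kL))$, as do those of a newform. Saving a power of $Nk^2$ would thus
require more information about $f$ than the integrality and the rough size of its
coefficients. Can the Hecke relations at the ordinary primes supply it?
\end{remark}

\begin{remark}
Our primes are ordinary at some place of $K_f$. When $K_f\neq\bQ$, the method does
not produce a prime with $\omega_f(p)=1$, because (\ref{final}) sees only the
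norm of the denominator. For the same reason, it does not produce a prime that is
ordinary for two given newforms. Do such primes always exist below a fixed power
of the conductors?
\end{remark}

\begin{thebibliography}{99}

\bibitem{bcgnt} G. Boxer, F. Calegari, T. Gee, J. Newton and J. A. Thorne,
{\it The Ramanujan and Sato--Tate conjectures for Bianchi modular forms},
Forum Math. Pi 13 (2025), e10.

\bibitem{cdt} F. Calegari, V. Dimitrov and Y. Tang, {\it The linear independence
of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$}, arXiv:2408.15403.

\bibitem{co} H. Cohen and J. Oesterl\'e, {\it Dimensions des espaces de formes
modulaires}, in Modular functions of one variable VI, Lecture Notes in Math. 627,
Springer, 1977, 69--78.

\bibitem{coleman} R. F. Coleman, {\it Classical and overconvergent modular forms},
Invent. Math. 124 (1996), 215--241.

\bibitem{deligne} P. Deligne, {\it La conjecture de Weil. I}, Publ. Math. IH\'ES
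43 (1974), 273--307.

\bibitem{gee} T. Gee, {\it The Sato--Tate conjecture for modular forms of weight
$3$}, Doc. Math. 14 (2009), 771--800.

\bibitem{gouvea} F. Q. Gouv\^ea, {\it Non-ordinary primes: a story}, Experiment.
Math. 6 (1997), 195--205.

\bibitem{hida} H. Hida, {\it Iwasawa modules attached to congruences of cusp
forms}, Ann. Sci. \'Ecole Norm. Sup. (4) 19 (1986), 231--273.

\bibitem{honda} T. Honda, {\it Formal groups and zeta-functions}, Osaka J. Math.
5 (1968), 199--213.

\bibitem{jmo} S. Jin, W. Ma and K. Ono, {\it A note on non-ordinary primes},
Proc. Amer. Math. Soc. 144 (2016), 4591--4597.

\bibitem{laurent} M. Laurent, {\it Sur quelques r\'esultats r\'ecents de
transcendance}, Ast\'erisque 198--200 (1991), 209--230.

\bibitem{linnik} Yu. V. Linnik, {\it On the least prime in an arithmetic
progression. I}, Mat. Sbornik 15(57) (1944), 139--178.

\bibitem{mason} G. Mason, {\it Vector-valued modular forms and linear differential
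operators}, Int. J. Number Theory 3 (2007), 377--390.

\bibitem{miyake} T. Miyake, {\it Modular forms}, Springer, 1989.

\bibitem{pz} V. Pa\c{s}ol and W. Zudilin, {\it Magnetic (quasi-)modular forms},
Nagoya Math. J. 248 (2022), 849--864.

\bibitem{pellarin} F. Pellarin, {\it On extremal quasi-modular forms after Kaneko
and Koike}, Kyushu J. Math. 74 (2020), 401--413.

\bibitem{shimura} G. Shimura, {\it Introduction to the arithmetic theory of
automorphic functions}, Princeton University Press, 1971.

\bibitem{wyz} H. Wang, S. Yi and B. Zhang, {\it A positive proportion of primes
are ordinary for Ramanujan's discriminant}, arXiv:2612.16169.

\end{thebibliography}

\end{document}
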